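\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{rema}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\app}{^{\mathrm{app}}}
\newcommand{\lc}{[\![}
\newcommand{\rf}{]\!]}
\newcommand{\fin}{\hfill$\square$\medskip}

\title{Failure of scattering in the energy space\\ for the defocusing cubic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\emph{We construct complex valued solutions of the defocusing cubic wave equation on $\R^{1+3}$ which have finite, arbitrarily small energy and do not scatter. Almost all of their energy falls behind every light cone and moves to frequency zero. The solutions are built from an infinite chain of four-wave interactions.}
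\end{abstract}

Let $u:\R^{1+3}\longrightarrow\C$ solve the defocusing cubic wave equation
\begin{equation}\label{nlw}
\partial_t^2u-\Delta u+|u|^2u=0 .
\end{equation}
Write $\partial u=(\partial_tu,\nabla u)$. All Cauchy data in $(\dot H^1\cap L^4)\times L^2$ give rise to a unique global solution, with conserved energy
\[
E(u)=\int_{\R^3}e(u)\,dx,\qquad e(u):=\tfrac12|\partial u|^2+\tfrac14|u|^4 .
\]
As in H\'elein \cite{helein}, call $\Theta_tu$ the free wave which has the same Cauchy data as $u$ at time $t$. The first integrals of \cite{helein} are obtained by transporting functionals along the curve $t\mapsto\Theta_tu$ for a short time. H\'elein asks whether this can be done up to $t=\pm\infty$, and in the first place whether $\Theta_tu$ has limits there. He expects a positive answer for cubic waves of finite energy, on the basis of the estimate
\begin{equation}\label{L3L6}
\int_{\R}\|u(t)\|_{L^6}^3\,dt<+\infty .
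\end{equation}
This is the problem of asymptotic completeness in the energy space. Scattering has been known since Strauss \cite{strauss} for data which decay at infinity. For data which only have finite energy the problem has, to our knowledge, remained open. We show that the answer for (\ref{nlw}) is negative.

\begin{theo}\label{theo-one}
For any $E_0>0$ and $\delta\in(0,1)$ there is a solution $u$ of (\ref{nlw}) with $E(u)=E_0$ such that, for every free wave $u_L$ of finite energy and every $R\in\R$,
\[
\limsup_{t\to+\infty}\tfrac12\|\partial u(t)-\partial u_L(t)\|_{L^2}^2\geq(1-\delta)E_0,
\qquad
\lim_{t\to+\infty}\int_{|x|<t-R}e(u)\,dx\geq(1-\delta)E_0 .
\]
In particular $\Theta_tu$ has no limit in the energy norm as $t\to+\infty$, and (\ref{L3L6}) fails.
\end{theo}

The obstruction is an inverse cascade, which is described by our Main Theorem.

\begin{theo}\label{theo-main}
For any $E_0>0$ and $\delta\in(0,1)$ there are a solution $u$ of (\ref{nlw}) with $E(u)=E_0$, times $t_k\to+\infty$ and fields $P_k\in\mathcal C_c^\infty(\R^3,\C^4)$ such that
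\[
\|\partial u(t_k)-P_k\|_{L^2}^2\leq\delta E_0,\qquad \|P_k\|_{L^2}^2\geq(2-\delta)E_0,
\]
\[
\operatorname{supp}P_k\subset\{|x|\leq t_k-t_k^{3/5}\},\qquad \|\nabla P_k\|_{L^2}\leq t_k^{-2/5}.
\]
\end{theo}

The mechanism is the following. A wave packet crosses a thin and intense auxiliary wave, the \emph{pump}. A four-wave resonance splits the packet into two packets of half its frequency. Other pumps act as mirrors and place these two packets end to end. The result is one packet, twice as long, on which the operation can be repeated. The frequency of a pump can be taken much lower than that of the packet, so its energy is small although its amplitude is large. In this way the energy which is spent or lost at the $j$-th step is only $O(j^{-4})$, and the process can go on forever.\\

\noindent\textbf{Plan of the paper}

Section 1 fixes conformal coordinates and the scales. Section 2 gives a lemma which turns a first approximation into an exponentially accurate one. In Section 3 we apply it to one four-wave interaction. There we allow an \emph{outgoing} wave to be prescribed, which prevents errors from passing from one step to the next. In Section 4 we choose a network of null lines without unwanted crossings, and in Section 5 we build an approximate solution along it. Section 6 contains an estimate for the linearized equation. Theorem \ref{theo-main} is proved in Section 7 and Theorem \ref{theo-one} in Section 8.\\

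\noindent\textbf{Further comments}

For the quintic equation all solutions of finite energy scatter \cite{bg}; see \cite{gv89} for earlier results on nonlinearities which vanish faster at the origin. For the cubic equation the energy is supercritical at large scales, and positive results use further hypotheses. Data of finite conformal energy are treated in \cite{strauss,gv87,bsz,bz}, data of finite weighted energy in \cite{yang,shen2}, and radial data in $\dot H^{1/2}\times\dot H^{-1/2}$ in \cite{dodson}. The closest work is that of Shen. For radial solutions of finite energy and powers $3\leq p<5$, he proved in \cite{shen1} that the energy splits into a scattering part and a \emph{retarded} part, which falls behind all light cones. He left open whether the retarded part can be nonzero. Scattering outside light cones holds without symmetry for $3<p<5$ \cite{shen3}. Theorem \ref{theo-one} shows that, for (\ref{nlw}) without symmetry, nearly all the energy can be retarded.

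Our solutions are complex valued and not radial, and we do not claim that $u(0)\in L^2$. The question in \cite{helein} is written for real $u$ and in $H^1\times L^2$. We do not settle the real valued case: we use in an essential way that $|u|^2u$ creates no harmonics out of a single phase.

Several ideas come from elsewhere. The framework is weakly nonlinear geometric optics with several phases \cite{jmr,cds}. The two explicit solutions in Section 3 are classical in optics \cite{abdp,kogelnik}. Chains of resonant quartets were used to move energy to high frequencies for Schr\"odinger equations in \cite{ckstt,cf,hptv}. Exponentially accurate approximations are played against a crude stability bound in \cite{gerard}, and solving backwards from a sequence of times goes back to \cite{merle}. The only theorems which we quote are the global existence of smooth solutions of (\ref{nlw}) for $\mathcal C_c^\infty$ data \cite{jorgens}, and the boundedness from $L^{4/3}(\R^{1+3})$ to $L^4(\R^{1+3})$ of the advanced Green operator of the wave equation \cite{strichartz}.

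\section{Notations and parameters}

\textbf{Coordinates} --- On $\{t+x_3>0\}$ we set
\[
s=\frac{-1}{t+x_3},\qquad y=(y_1,y_2)=\frac{(x_1,x_2)}{t+x_3},\qquad z=\frac{t^2-|x|^2}{t+x_3},\qquad u=|s|\,w .
\]
Then $-ds\,dz+|dy|^2=s^2(-dt^2+|dx|^2)$. So the causal relation is preserved, the space-time $L^4$ norms of $u$ and $w$ agree up to a constant, and (\ref{nlw}) becomes
\[
\square w+|w|^2w=0,\qquad \square:=4\partial_s\partial_z-\Delta_y .
\]
The cone $\{t>|x|\}$ becomes $\{s<0,\ z>0\}$. We have $2t=z+(1+|y|^2)/|s|$ and
\begin{equation}\label{derivatives}
\tfrac12(\partial_t-\partial_{x_3})=\partial_z,\quad
\partial_{x_i}=|s|\partial_{y_i}-2y_i\partial_z\ (i=1,2),\quad
\tfrac12(\partial_t+\partial_{x_3})=s^2\partial_s+s\,y\cdot\partial_y+|y|^2\partial_z .
\end{equation}

\noindent\textbf{Null lines} --- Lines, planes, balls and distances refer to the variables $(s,y_1,z)$; the variable $y_2$ is a parameter. For $v,v'\in\R$ let
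\[
\nn(v):=\partial_s+v\partial_{y_1}+v^2\partial_z,\qquad h_{v,v'}:=z-(v+v')y_1+vv's,
\]
so that $h_{v,v'}(\nn(v''))=(v''-v)(v''-v')$. A line directed by $\nn(v)$ is null and we say that it has \emph{velocity} $v$. Such lines are labelled by $Y_v:=y_1-vs$ and $Z_v:=h_{v,v}$. Since $\nn(v)$ is quadratic in $v$, four distinct velocities satisfy
\begin{equation}\label{divided}
\sum_{i}\frac{\nn(v_i)}{\prod_{k\neq i}(v_i-v_k)}=0,
\end{equation}
and the $Z_{v_i}$ satisfy the same relation. The signs alternate when the $v_i$ are ordered.\\

\noindent\textbf{Parameters} --- The construction has stages $j\geq j_0$. At stage $j$ we use
\[
\eps=j^{-16},\qquad\hbox{and}\qquad \eps^{-1}\ll M\ll\alpha\ll\Lambda\ll\eta^{-1}\ll\phi^{-1}\ll\beta .
\]
Each of these is a fixed power of $j$, with an exponent which is large compared with the previous ones. We also use
\[
N=2^{j/4},\qquad L=N^4,\qquad \rho=\eps\phi^2/N,\qquad \sigma=\rho^2/L,\qquad J=N^{0.45}.
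\]
The index $j$ is displayed only when needed. After the exponents we fix a small $\dd>0$, and finally a large $j_0$. Constants never depend on $j$ or $j_0$. They may depend on $\dd$, except in $O(\dd^2)$ and $O(\dd^3)$. In a bound $j^C$ the constant may depend on all the exponents, but in $\eps^{-C}$ and $\eta^{-C}$ it is absolute. We write $O_*(X)$ for $O(\eta^{-C}X)$.\\

\noindent\textbf{Frames} --- Let $c_j:=\rho_j/\sigma_j$ and $\bar v_j:=3\sum_{1\leq i\leq j}c_i$. Up to a translation, \emph{frame $j$} is defined by
\[
s=\sigma s',\quad y_1=\rho y_1'+\bar v_{j-1}\sigma s',\quad z=Lz'+2\bar v_{j-1}\rho y_1'+\bar v_{j-1}^2\sigma s',\quad y_2=y_2',\quad w=w'/\rho .
\]
Velocity $v$ in this frame is velocity $\bar v_{j-1}+c_jv$ in the original variables. The equation is unchanged, except that $\partial_{y_2}^2$ gets the factor $\rho^2$. We drop the primes. The changes between consecutive frames have bounded linear parts. A \emph{tube} is the set of points within distance $O(1)$ of a line, in frame $j$, with $|y_2|\leq3\dd$.\\

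\noindent\textbf{Tame functions} --- A smooth function $f$ in frame $j$ is \emph{tame} if, for some $c,C>0$,
\[
\|\partial^\gamma f\|_\infty\leq j^{C(1+|\gamma|)}\gamma!\qquad\hbox{for }|\gamma|\leq cJ .
\]
A function is \emph{negligible} if it is bounded by $e^{-cJ}$. Tameness is preserved by sums, products, derivatives, affine substitutions of norm $\leq j^C$, and integration over segments of length $\leq j^C$. If $f$ is real and tame, and $h$ is holomorphic and bounded by $j^C$ within distance $j^{-C}$ of the range of $f$, then $h\circ f$ is tame by Cauchy's method of majorants. In particular $e^{\ii f}$ is tame.

All our cut-off functions are tame. To get them, convolve an indicator function with a smooth bump and with the normalized indicators of intervals of lengths $c/(k\log J)$, $1\leq k\leq J$. The derivative of order $l\leq J$ is then bounded by $(Cj)^l\,l!$. Each object below is obtained by a bounded number of operations, so that the constants are uniform in $j$.\\

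\noindent\textbf{Beams} --- Let $j^{-C}\leq\nu\lesssim1$, $|v|\leq j^C$ and $V:=4\nu\,\nn(v)$. A \emph{beam} is a function
\[
w=\sqrt N\,a\,e^{\ii N\nu Z_v}
\]
on a piece of a tube of velocity $v$, where $a$ is tame and supported in the tube, and
\begin{equation}\label{beam}
\ii Va+|a|^2a+N^{-1}\square a\quad\hbox{is negligible}.
\end{equation}
This says that $\square w+|w|^2w$ is negligible. The \emph{energy} of the beam is
\begin{equation}\label{beam-energy}
\frac{\nu^2}{\eps\phi^2}\int|a|^2\,dY_v\,dZ_v\,dy_2 .
\end{equation}
Since $V|a|^2=O(j^C/N)$, it does not depend on the cross-section, up to $O(j^C/N)$. In the original variables it equals $\xi^2\int|w|^2dz\,dy$, where $\xi:=N\nu/L$ is the \emph{frequency}.

Assume $\nu\asymp1$ and $|v|\lesssim1$. The beam has the \emph{profile} $f$ if
\[
a=\phi\,e^{\ii\lambda}\big(f+O(\eps^{-C}/M)\big),
\]
where $f$ and $\lambda$ are real, tame and constant along $V$, $\lambda$ is affine, $\|f\|_{\mathcal C^1}\leq\eps^{-C}$, and $f$ is supported in a tube and in $\{|y_2|\leq2\dd\}$.

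\section{Correction of approximate solutions}

Let $\Omega$ be the product of a convex set of diameter $\leq j^C$ by the $y_2$ axis. We consider maps $U=(U_n)$ from $\Omega$ to a weighted $\ell^1$ space. Given closed sets $K_n$, let $\mathcal C$ be the space of smooth $U$ with finitely many nonzero components and with $\operatorname{supp}U_n\subset K_n$. Let $\|\cdot\|_\Y$ be a norm with $\|\cdot\|_\Y\leq j^C\|\cdot\|_\infty$. We study the equation
\begin{equation}\label{abstract}
\mathcal LU=\mathcal N(U)+N^{-1}\mathcal K(U),
\end{equation}
whose right hand side is assumed to map $\mathcal C$ to itself. Linear and polynomial maps are understood over $\R$. The operator $\mathcal L$ is a differential operator with constant coefficients plus a tame linear map. The map $\mathcal N=\sum_p\mathcal N^{(p)}$ is a polynomial in $U$ of bounded degree with tame coefficients. The map $\mathcal K$ is a sum of boundedly many terms $B\,\partial^\gamma(\mathcal N_1(U))$, where $|\gamma|\leq2$, $B$ is a tame linear map and $\mathcal N_1$ is another such polynomial. In the notation of \cite{helein}, let
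\[
\lc\mathcal N\rf(\vartheta):=\sum_p\|\mathcal N^{(p)}\|\,\vartheta^p,
\]
where $\|\mathcal N^{(p)}\|$ is the norm of $\mathcal N^{(p)}$ as a $p$-linear map from $L^\infty$ to $\Y$.

\begin{lemm}\label{lemma-correction}
Assume that $\mathcal L$ is a bijection of $\mathcal C$ and that, for some $\Gamma\leq j^C$ and $j^{-C}\leq\vartheta\leq1$,
\[
\|U\|_\infty\leq\Gamma\|\mathcal LU\|_\Y\quad\hbox{on }\mathcal C,\qquad \Gamma\,\lc\mathcal N\rf(2\vartheta)\leq\vartheta/8 .
\]
Then there is a tame $U\in\mathcal C$ with $\|U\|_\infty\leq\vartheta$ which solves (\ref{abstract}) up to a negligible error.
\end{lemm}
\emph{Proof} --- Set $|U|_l:=\sum_{|\gamma|\leq l}\|\partial^\gamma U\|_\infty/(\gamma!R^{|\gamma|})$ and define $|U|_{l,\Y}$ in the same way. The norms $|\cdot|_l$ are submultiplicative, and $|\partial U|_{l-1}\leq lR\,|U|_l$ for any first order derivative. We take $l\leq l_0:=\lfloor cJ\rfloor$. Given $A$, we can take for $R$ a power of $j$ so large that, in the norm of each coefficient, the terms with $\gamma\neq0$ add up to at most $j^{-A}$.

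We apply the estimate for $\mathcal L$ to each $\partial^\gamma U\in\mathcal C$. For large $A$ the commutators can be absorbed, and we get $|U|_l\leq2\Gamma|\mathcal LU|_{l,\Y}$. By Leibniz' rule the norm of $\mathcal N^{(p)}$ from $|\cdot|_l$ to $|\cdot|_{l,\Y}$ is at most $\|\mathcal N^{(p)}\|+j^{C-A}$. On the ball $|U|_l\leq\vartheta$, the map $N^{-1}\mathcal K$ has size and Lipschitz constant at most $j^CJ^2/N=j^CN^{-0.1}$ with values in $|\cdot|_{l-2}$. Note also that $\lc\mathcal N\rf'(\vartheta)\leq\lc\mathcal N\rf(2\vartheta)/\vartheta$. Hence $\mathcal L^{-1}(\mathcal N+N^{-1}\mathcal K)$ maps this ball into the ball $|U|_{l-2}\leq\vartheta$, with Lipschitz constant $1/2$.

Iterate this map $k=\lfloor l_0/4\rfloor$ times, starting from $0$. The last iterate satisfies $|U|_{l_0-2k}\leq\vartheta$, so it is tame. In this norm it differs from the previous iterate by at most $2^{1-k}$. So the error in (\ref{abstract}) is at most $j^C2^{-k}$.\fin

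\begin{lemm}\label{lemma-beam}
(i) For any profile $f$ there is a beam of length $4\Lambda^2$ with this profile.

(ii) A beam given for $0\leq\tau\leq4$, where $\tau$ is a tame affine function with $V\tau=1$, can be continued to $0\leq\tau\leq j^C$ after a modification in $\{\tau\geq1\}$.
\end{lemm}
\emph{Proof} --- Let $a^0$ be tame and supported in a tube, with $\ii Va^0+|a^0|^2a^0=O(N^{-1/2})$ for $0\leq\tau\leq j^C$. We look for $a=a^0+U$, with $U$ supported in the part $\{\tau\geq1\}$ of the tube. The linear part of (\ref{beam}) is $\mathcal LU=\ii VU+2|a^0|^2U+(a^0)^2\overline U$. On each line parallel to $V$, multiply $a^0$ and $U$ by $\exp(-\ii\int|a^0|^2d\tau)$. Then $a^0$ becomes a constant $a_*$, up to $O(j^CN^{-1/2})$, and up to the same error $\mathcal LU=0$ becomes $VU=2\ii a_*\operatorname{Re}(\overline{a_*}U)$. The right hand side is nilpotent, so $\|\mathcal L^{-1}\|\leq j^C$ in $L^\infty$.

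We multiply the error of $a^0$ in (\ref{beam}) by a cut-off which is $0$ for $\tau\leq1$ and $1$ for $\tau\geq2$. Lemma \ref{lemma-correction} then applies with $\vartheta=\phi/M$. The result satisfies (\ref{beam}) for $\tau\geq2$, and also for $\tau\leq2$ if $a^0$ does.

For (i) take $a^0=\phi f\exp(\ii\phi^2f^2\tau)$, and note that $\phi^2f^2\tau=O_*(\phi^2)$. For (ii) let $a_3$ be the value of the given amplitude $a$ on $\{\tau=3\}$, extended along $V$. The function $a_3\exp(\ii|a_3|^2(\tau-3))$ differs from $a$ by $O(j^C/N)$. We get $a^0$ by passing from $a$ to this function with a cut-off in $3\leq\tau\leq4$.\fin

\section{Four-wave interactions}

We work in frame $j$. Consider four directions $V_i=4\nu_i\nn(v_i)$, $0\leq i\leq3$, with
\[
V_0+V_3=V_1+V_2,\qquad \nu_0\asymp1,\qquad v_3=\beta .
\]
Wave $3$ is the pump. The ratios of the $\nu_i$ are given by (\ref{divided}). We use two configurations.
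\begin{itemize}
\item In a \emph{mirror}, $v_1<v_0$ are bounded, $v_0-v_1\asymp1$ and $v_2=\alpha$. Then $\nu_2\asymp1/\alpha$, $\nu_3\asymp\alpha/\beta^2$, and the quantity
\begin{equation}\label{invariant}
\nu_i(\alpha-v_i)(\beta-v_i)
\end{equation}
is the same for $i=0,1$. One of the waves $0,1$ is called the \emph{source} $S$ and the other one the \emph{target} $T$.
\item In a \emph{splitter}, $v_0=0$, $v_1=-\alpha/(\alpha-2)$ and $v_2=1$. Then $\nu_3\asymp\beta^{-2}$ and (\ref{invariant}) is the same for $i=1,2$. Both $\nu_1$ and $\nu_2$ are $\nu_0/2+O(1/\alpha)$.
\end{itemize}
In both cases $1\lesssim|V_i|\lesssim\alpha$. Let $v_*$ be bounded and at distance $\asymp1$ from the interval spanned by the bounded velocities. Set $\ell:=\pm h_{\beta,v_*}/\beta$ and $\ell_i:=\ell(V_i)$. Then $\ell_3=0$ and $|\ell_i|\asymp1$ for $i\leq2$. We choose the sign so that $\ell_i>0$ when $v_i$ is bounded.

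The interaction takes place near the plane $\Pi:=\{\ell=0\}$. The \emph{trace} of a profile $f$ of wave $i$ is $\hat f:=\ell_i^{1/2}f|_\Pi$. With $d\varsigma:=ds\,dy\,dz/d\ell$ on $\Pi$ we have
\begin{equation}\label{flux}
4\nu_i\int f^2\,dY_{v_i}\,dZ_{v_i}\,dy_2=\int_\Pi\hat f^2\,d\varsigma .
\end{equation}

Let $\theta_i:=N\nu_iZ_{v_i}$ and, for $n\in\Z^2$, $\theta_n:=\theta_0+n_1(\theta_1-\theta_0)+n_2(\theta_2-\theta_0)$. We identify $0,1,2,3$ with the \emph{corners} $(0,0),(1,0),(0,1),(1,1)$. A \emph{junction} is a finite sum
\[
w=\sqrt N\sum_na_ne^{\ii\theta_n}
\]
with tame amplitudes and with the following properties. The error $\square w+|w|^2w$ is negligible. The four corner amplitudes are supported in tubes around the lines $\R V_i$. The other amplitudes satisfy $\sum|a_n|\leq N^{-1/2}$ and are supported in a ball of radius $O(\alpha)$, the \emph{core}. Outside the core $w$ consists of four incoming and four outgoing beams, which are disjoint.

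\begin{prop}\label{prop-junction}
(i) \emph{Mirror.} Let $0<\omega\leq\pi/2-\eps$. Let $m:\Pi\to[0,1]$ be tame, with $\|m\|_{\mathcal C^1}\leq\eps^{-C}$, and supported in a ball of radius $O(1)$ and in $\{|y_2|\leq2\dd\}$. Let an incoming source beam and an outgoing target beam be given up to distance $\sqrt\Lambda$, with profiles $f_S$ and $f_T$. Then there is a junction which coincides with these beams beyond distance $O(\alpha)$. Its outgoing source beam and its incoming target beam have profiles, with respective traces
\begin{equation}\label{mirror}
\frac{\hat f_S-\hat f_T\sin\omega m}{\cos\omega m}\qquad\hbox{and}\qquad\frac{\hat f_T-\hat f_S\sin\omega m}{\cos\omega m}.
\end{equation}

(ii) \emph{Splitter.} Let an incoming beam $0$ be given up to distance $\sqrt\Lambda$, with a profile $f\geq0$ such that $\max f\asymp1$. Set $A:=\log(1/\eps)$, $F:=\hat f/\tanh A$ and $\omega:=A/\max F$. Then there is a junction which coincides with this beam beyond distance $O(\alpha)$. Its beams $0,1,2$ have profiles, with traces
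\begin{equation}\label{splitter}
F\tanh(A-F\varpi),\qquad \frac F{\cosh(A-F\varpi)},\qquad \frac F{\cosh(A-F\varpi)},
\end{equation}
where $\varpi=0$ for the incoming beams and $\varpi=\omega$ for the outgoing ones.

In both cases the beams which were not given extend to distance $\Lambda^2$, and the outgoing pump to any distance $j^C$. The beams of velocity $\alpha$ or $\beta$ have energy $O(\eps)$.
\end{prop}
\emph{Proof} --- \emph{Step 1: Equations and supports} --- We have $\square e^{\ii\theta_n}=Q_ne^{\ii\theta_n}$, where $Q_n$ is quadratic in $n$ and vanishes at the corners. Computing the coefficients of $n_1^2$ and $n_2^2$ gives
\[
Q_n=4N^2\nu_0\sum_{i=1,2}\nu_i(v_i-v_0)^2\,n_i(n_i-1).
\]
Hence $Q_n\gtrsim N^2(1+|n|)^2$ if $n$ is not a corner. Let $C_n:=\sum_{n'-n''+n'''=n}a_{n'}\overline{a_{n''}}a_{n'''}$, and extend $V_n$ from the corners to $\Z^2$ as an affine function of $n$. The equations to be solved are
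\begin{align}
\ii V_ia_i+C_i+N^{-1}\square a_i&=0&&\hbox{at the corners},\label{corner}\\
Q_na_n+NC_n+(\ii NV_n+\square)a_n&=0&&\hbox{elsewhere}.\label{noncorner}
\end{align}
We work in $\ell^1(\Z^2)$ with the weight $(1+|n|)^2$, on which $(a_n)\mapsto(C_n)$ is a bounded cubic map.

For each of the six pairs of corners let
\[
B_{ik}:=\{|h_{v_i,v_k}|\leq C_0(1+|v_i|)(1+|v_k|),\ |y_2|\leq3\dd\}.
\]
Let $\mathcal T_n$ be the intersection of those $B_{ik}$ for which $n$ is not on the line through the two \emph{other} corners. A line of $\Z^2$ is stable under $(n',n'',n''')\mapsto n'-n''+n'''$. Therefore, if $\operatorname{supp}a_n\subset\mathcal T_n$ for all $n$, then $\operatorname{supp}C_n\subset\mathcal T_n$ for all $n$.

For a corner, $\mathcal T_i=\bigcap_{k\neq i}B_{ik}$ is invariant along $V_i$ and is contained in a tube. It contains any given tube around $\R V_i$ if the constant $C_0$ is large. We choose $C_0$ so that the $\mathcal T_i$ contain the given beams and the approximations of Steps 2 and 3. If $n$ is not a corner it lies on at most one of the six lines, so $\mathcal T_n$ is contained in some $\mathcal T_i\cap\mathcal T_k$ with $i\neq k$. The angles between the $V_i$ are $\gtrsim1/\alpha$. So these intersections lie in a ball of radius $R_0=O(\alpha)$.\\

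\noindent\emph{Step 2: Removal of the large phases} --- Let $\zeta:=\ell/\eta$. Let $g(\zeta)$ be a multiple of a cut-off, supported in $[-1,1]$ and equal to its maximum $g_0$ on $[-1+\eta,1-\eta]$, with $\int g=\omega$. Note that $\omega\lesssim\log(1/\eps)$. Let $\chi$ be a cut-off which is constant along $V_3$ and supported in a tube. We require $\chi=1$ for $|y_2|\leq2\dd$ within distance $1$ of the supports of the given traces and of $m$. Set $G:=g(\zeta)\chi$, so that $V_3G=0$.

Let $\mu_0=\mu_1=1$. Let $\mu_2=M$ for a mirror and $\mu_2=1$ for a splitter. We substitute
\[
a_i=\phi\mu_i|\ell_i|^{-1/2}e^{\ii\Psi_i}b_i\quad(i\leq2),\qquad a_3=He^{\ii\Psi_3}b_3,\qquad H:=\frac{|\ell_0\ell_1\ell_2|^{1/2}}{2\phi\mu_2\eta}.
\]
Each wave has a \emph{marked end}. It is the outgoing end for the target of a mirror, and the incoming end in all other cases. For $i\leq2$ we define $\Psi_i$ by $V_i\Psi_i=2H^2G^2$, with $\Psi_i=\lambda_i$ on the marked side of the slab $\{|\zeta|\leq1\}$. Here $\lambda_i$ is affine and constant along $V_i$. For $i=0,1$ it is the phase of the given beam, except that $\lambda_1=0$ for a splitter. Let $\tau$ be linear with $V_3\tau=1$ and $|\nabla\tau|\lesssim1$. We fix $\lambda_2$ by asking that $\lambda_1+\lambda_2-\lambda_0=H^2g_0^2\tau$ on $\Pi$. Finally we set
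\[
\Psi_3:=H^2G^2\tau+\Psi_*(\zeta),\qquad \Delta:=\Psi_1+\Psi_2-\Psi_0-\Psi_3 .
\]
A line parallel to $V_i$, $i\leq2$, crosses the slab over a length $O(\alpha\eta)$. So $\Psi_i-\lambda_i$ depends only on $\zeta$ within distance $1/2$ of the supports above. If moreover $|\zeta|\leq1-\eta$, then $\Delta$ depends only on $\zeta$, by the choice of $\lambda_2$. We choose $\Psi_*$ so that $\Delta=\pi/2$ there. For a mirror whose source is wave $1$ we take $\Delta=-\pi/2$ instead. All these phases are tame.

Let $D_i:=\eta V_i/|\ell_i|$, so that $D_i\zeta=\pm1$. Leave aside for a moment the terms $N^{-1}\square a_i$ and the terms which contain a non-corner amplitude. Then (\ref{corner}) reads
\begin{equation}\label{system}
\begin{aligned}
D_0b_0&=\ii e^{\ii\Delta}b_1b_2\overline{b_3}+\ii\eta|\ell_0|^{-1}\Xi_0b_0,\\
D_1b_1&=\ii e^{-\ii\Delta}b_0\overline{b_2}b_3+\ii\eta|\ell_1|^{-1}\Xi_1b_1,\\
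D_2b_2&=\ii\mu_2^{-2}e^{-\ii\Delta}b_0\overline{b_1}b_3+\ii\eta|\ell_2|^{-1}\Xi_2b_2,\\
V_3b_3&=\ii\Xi_3b_3+2\ii H^{-1}e^{-\ii\Psi_3}a_1a_2\overline{a_0},
\end{aligned}
\end{equation}
with the real coefficients
\[
\Xi_3=H^2(|b_3|^2-G^2)+2\sum_{k\leq2}|a_k|^2,\qquad
\Xi_i=\Xi_3+H^2(|b_3|^2-G^2)-|a_i|^2\quad(i\leq2).
\]

\noindent\emph{Step 3: First approximation} --- Let $\varpi(\zeta):=\int_{-\infty}^\zeta g$. Over each point of $\Pi$ we solve an ordinary differential equation in $\varpi\in[0,\omega]$. For a splitter it is
\[
b_0'=-b_1b_2,\qquad b_1'=b_0b_2,\qquad b_2'=b_0b_1,
\]
and we take the solution (\ref{splitter}). For a mirror we take $b_2=m$ and
\[
b_S'=-mb_T,\qquad b_T'=mb_S,\qquad b_S(0)=\hat f_S,\qquad b_T(\omega)=\hat f_T .
\]
Then $b_S(\omega)$ and $b_T(0)$ are given by (\ref{mirror}). In both cases the solutions are tame and $O(\eps^{-C})$ in $\mathcal C^1$. For $i\leq2$, let $b_i^0$ be the $i$-th component, evaluated at $\varpi(\zeta)$ and at the projection on $\Pi$ along $V_i$. On a marked end which carries a given beam, we pass from this function to the given beam by a cut-off between the distances $R_0$ and $2R_0$. During the proof we truncate the given beam beyond $5R_0$.

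We measure a right hand side in one of the first three equations by the supremum, over all lines parallel to $V_i$, of its $L^1(d\zeta)$ norm. Insert $(b_0^0,b_1^0,b_2^0,G)$ in these equations, in the ball of radius $3\Lambda^2$. The errors are:
\begin{itemize}
\item $O(\eps^{-C}\alpha\eta)$, since the three projections differ by $O(\alpha\eta)$ in the slab;
\item $O(\eps^{-C}\eta)$ from the layers $1-\eta\leq|\zeta|\leq1$;
\item $O(\eps^{-C}/M^2)$ from the third equation of a mirror;
\item $O(\eps^{-C}/M)$ from the passage to the given beams, by (\ref{beam});
\item $O_*(\phi^2)$ from the $\Xi_i$.
\end{itemize}
Their sum is $O(\eps^{-C}/M)$.\\

\noindent\emph{Step 4: The unknowns} --- We set $b_i=b_i^0+U_i$ for $i\leq2$, and $a_n=N^{-1/2}U_n$ if $n$ is not a corner. Because of the large factor $H^2$, the phase of the pump needs an unknown of its own. We write
\[
b_3=G\,(1+\ii q-q^2/2)+p,\qquad p=\phi^{7/2}U_3,\qquad q=\phi^{5/4}U_4,
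\]
with $U_4$ real. Let $\chi_3$ be a cut-off supported in $\mathcal T_3$ and equal to $1$ on $\operatorname{supp}G$. The last equation in (\ref{system}) follows from
\begin{equation}\label{pq}
V_3q=\chi_3\Xi_3,\qquad V_3p=\ii\Xi_3\,(p-Gq^2/2)+2\ii H^{-1}e^{-\ii\Psi_3}a_1a_2\overline{a_0}.
\end{equation}
Since $|1+\ii q-q^2/2|^2=1+q^4/4$ and $H^2=O_*(\phi^{-2})$, each $\Xi_i$ is a polynomial in $U$ with coefficients $O_*(\phi^{3/2})$. The right hand side of the equation for $p$ has coefficients $O_*(\phi^4)$. So (\ref{pq}) expresses $V_3U_4$ and $V_3U_3$ as polynomials with coefficients $O_*(\phi^{1/4})$.

We now restore the terms which were left aside, adding those of the pump to the equation for $p$. They either have the form $N^{-1}\mathcal K$ or have coefficients $O(j^CN^{-1/2})$. After multiplication by $N^{1/2}/Q_n$, Equation (\ref{noncorner}) expresses $U_n$ by terms of these two kinds. Thus the whole system has the form (\ref{abstract}), where we put all the terms independent of $U$ in $\mathcal N^{(0)}$ and define $\mathcal L$ as follows.

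For $i\leq2$, $(\mathcal LU)_i$ is $D_iU_i$ minus the linearization in $(U_0,U_1,U_2)$ of the first term on the right of (\ref{system}), taken with $b_3=G$. The exception is $(\mathcal LU)_2=D_2U_2$ for a mirror. The remaining components are $V_3U_3$, $V_3U_4$ and $U_n$. The norm $\Y$ is that of Step 3 for $i\leq2$, its analogue with $d\tau$ for $i=3,4$, and the uniform norm for the other components.

Let $\Omega$ be given by the ball of radius $3\Lambda^2$. Let $K_i$ be $\mathcal T_i$ without the far part of its marked end. This part starts at distance $4R_0$ if the end carries a given beam, and at distance $2\Lambda^2$ otherwise. Let $K_4=K_3$, and $K_n=\mathcal T_n$ if $n$ is not a corner. We cut off $\mathcal N^{(0)}$ just before these far parts. This changes it only beyond distance $\Lambda^2$, or where the approximation is a given beam. By Step 1, the right hand side of (\ref{abstract}) now preserves $\mathcal C$.\\

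\noindent\emph{Step 5: The linear problem} --- We solve $\mathcal LU=W$ by integrating each component from its marked end. By Step 1 this preserves the supports. We claim that $\Gamma\leq\eps^{-C}$. Only $U_0,U_1,U_2$ need an argument. For a splitter all three are integrated in the direction of increasing $\zeta$, with coefficients $O(g)$. Gronwall's lemma then gives the factor $e^{C\omega}\leq\eps^{-C}$.

For a mirror we first find $U_2$. The coefficients which couple $U_S$ and $U_T$ have modulus $\leq g$, because $0\leq m\leq1$. So the Neumann series for $(U_S,U_T)$ is dominated term by term by the one for
\[
X_S(\varpi)=D+\int_0^\varpi X_T,\qquad X_T(\varpi)=D+\int_\varpi^\omega X_S,\qquad D:=\eps^{-C}\|W\|_\Y .
\]
Since $\omega\leq\pi/2-\eps$, this system has the positive supersolution
\[
(X_S,X_T)=\frac{D}{\sin(\eps/2)}\big(\sin(\varpi+\eps/2),\ \cos(\varpi+\eps/2)\big).
\]
Hence the powers of the integral operator decay geometrically. This gives existence, uniqueness and the bound. The integral operator commutes with derivatives up to terms of lower order, so the solution is smooth.\\

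\noindent\emph{Step 6: Conclusion} --- By Steps 3 and 4,
\[
\|\mathcal N^{(0)}\|+\|\mathcal N^{(1)}\|\leq\eps^{-C}/M,\qquad \sum_{p\geq2}\|\mathcal N^{(p)}\|\leq\eps^{-C}.
\]
So Lemma \ref{lemma-correction} applies with $\vartheta=\eps^{-C'}/M$, for a large absolute constant $C'$. The error stays negligible after multiplication by $Q_n$, thanks to the weight in $\ell^1$. On each side of the slab, $\Psi_i-\lambda_i$ is constant on the lines which carry the profile. This gives the stated profiles. The outgoing pump is continued by Lemma \ref{lemma-beam}.

It remains to bound two energies. The quantity (\ref{beam-energy}) is $\nu/(4\eps\phi^2)$ times the flux of $|a|^2V$. For the pump this flux is $O_*(\phi^{-2})$ and $\nu_3\lesssim\alpha/\beta^2$, so its energy is $O_*(\phi^{-4}\beta^{-2})$. For wave $2$ of a mirror, consider the lines parallel to $V_2$ which meet $\operatorname{supp}m$ or $\mathcal T_0\cap\{|\zeta|\leq1\}$. They cut $\Pi$ in a bounded set, and $|b_2|\leq2$ on them. On all the other lines $b_2=O_*(\phi)$, by the third equation. So the flux is $O(\phi^2M^2)$ and the energy is $O(M^2/(\eps\alpha))$. Both energies are $O(\eps)$.\fin

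\section{A network of null lines}

Stage $j$ is a null quadrilateral. In frame $j$ set $v_\circ:=0$ if $4$ divides $j$, and $v_\circ:=-\alpha/(\alpha-2)$ otherwise. Multiplying (\ref{divided}) by $\Lambda$ we get
\[
\tau_\circ\nn(v_\circ)+\tau_2\nn(2)=\tau_1\nn(1)+\tau_3\nn(3).
\]
Here $(\tau_\circ,\tau_1,\tau_2,\tau_3)/\Lambda$ is $(\frac16,\frac12,\frac12,\frac16)$ in the first case and $(\frac1{24},\frac14,\frac13,\frac18)+o(1)$ in the second. The vertices are
\[
X_0,\qquad X_1=X_0+\tau_\circ\nn(v_\circ),\qquad X_2=X_0+\tau_1\nn(1),\qquad X_3=X_1+\tau_2\nn(2)=X_2+\tau_3\nn(3).
\]
The first vertex of stage $j+1$ is $X_3+\tau_4\nn(3)$, where $\tau_4\in[\Lambda,2\Lambda]$ is to be chosen. The segment which leads there is \emph{link $j$}. It has velocity $\bar v_j$ in the original variables, hence velocity $0$ in frame $j+1$. Link $j_0-1$ is a half-line which ends at the first vertex. The \emph{lines of stage $j$} are the lines which contain the four sides and the links $j-1$ and $j$, together with the lines of velocities $\alpha$ and $\beta$ through each vertex.

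We return to the original variables. The first vertex is placed at $z=\Lambda_{j_0}L_{j_0}$. The coordinates $(s,y_1)$ of the vertices converge as $j\to\infty$, and we translate so that their limit is $(0,0)$. The vertices of stage $j$ then satisfy $-s\asymp\Lambda\sigma$, $|y_1|\lesssim\Lambda\rho$ and $z\asymp\Lambda L$.

Since $c_{j+1}/c_j\to2^{5/4}$, we have $\bar v_{j-1}/c_j\to2.17\ldots$ and $\bar v_{j-2}/c_j\to0.91\ldots$. Hence the velocity $v$ of a line of stage $j$ satisfies $1.1\,c_j\leq v\leq j^Cc_j$, and
\begin{equation}\label{gap}
|v-\bar v_i|\asymp v\qquad\hbox{for }i\leq j,\hbox{ unless the line contains link }i .
\end{equation}
Surround each line of stage $j$ by a tube whose radius is a fixed large constant. Truncate these tubes to $\{s<0,\ z>-L_j\}$, and call their union $\Sigma_j$. On $\Sigma_j$ we have
\begin{equation}\label{box}
|s|\lesssim\Lambda\sigma,\qquad |y_1|\leq j^C\rho,\qquad |z|\leq j^CL .
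\end{equation}
In frame $j$ these truncated tubes have length $O(\alpha^2\Lambda)$, apart from the outgoing halves of those of velocity $\beta$.

\begin{lemm}\label{lemma-network}
The lengths $\tau_4$ can be chosen so that, for some constant $C_1$:

(i) if $i<j-C_1\log j$, then $\Sigma_i$ does not meet the causal future of $\Sigma_j$;

(ii) the truncated tubes around two lines without a common vertex are disjoint.
\end{lemm}
\emph{Proof} --- Take the $\tau_4$ independent and uniformly distributed. We shall exclude $O(\log i)$ events of probability $O(1/\Lambda_i)$ for each $i\geq j_0$. Their total probability is less than $1$ if $j_0$ is large. We assign each line to the last stage to which it belongs.

(i) Consider a line assigned to stage $i$, with velocity $v$. The function $y_1-vs$ is constant on it and varies by $O(v\sigma_i)$ on its tube. This constant is an affine function of the length $\tau_4$ of link $i$, with a slope of modulus $|v-\bar v_i|\sigma_i\asymp v\sigma_i$. So outside an event of probability $O(1/\Lambda_i)$ we have $|y_1-vs|\geq\rho_i$ on the tube.

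Suppose that a point of this truncated tube lies in the future of a point of $\Sigma_j$, with $j>i$. Between the two points, the square of the increment of $y_1$ is at most the product of the increments of $s$ and $z$. By (\ref{box}) the first point then satisfies $|s|\leq j^C\sigma_j$ and $|y_1|\leq j^C\rho_j$. Hence $\rho_i\leq j^C\rho_j$, which gives $j-i\lesssim\log j$.

(ii) Let $v,v'$ be the two velocities. The function $h=h_{v,v'}$ is constant on both lines. It suffices to show that the two constants differ by more than the variation of $h$ on the tubes.

Suppose first that both lines belong to one stage, and use its frame. The variation is $O((1+|v|)(1+|v'|))$, and we claim that the difference is $\gtrsim\Lambda(1+|v|)(1+|v'|)$. If the lines pass through the ends of a side $\tau\nn(v'')$, then neither contains this side, and the difference is $\tau(v''-v)(v''-v')$. Otherwise they pass through opposite vertices and contain no side. If $v,v'\in\{\alpha,\beta\}$, the difference is equivalent to $(\tau_\circ+\tau_2)vv'$ or to $(\tau_1-\tau_\circ)vv'$. The last case is $v=0\neq v_\circ$ at $X_0$ and $v'\in\{\alpha,\beta\}$ at $X_3$. There the difference is equivalent to $(2\tau_2-\tau_\circ)v'$. The claim holds in each case.

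Suppose now that the lines have no common stage and are assigned to stages $i<j$. By (i) we may assume $j-i\lesssim\log i$. In the original variables the variation of $h$ on both tubes is $O(vv'\sigma_i)$, because $v\geq c_i$, $v'\geq c_j$ and $\rho_j\leq\rho_i$. The difference of the two constants is an affine function of the length of link $i$, with slope $\pm(\bar v_i-v)(\bar v_i-v')\sigma_i$. By (\ref{gap}) this has modulus $\asymp vv'\sigma_i$. So the tubes are disjoint outside an event of probability $O(1/\Lambda_i)$.\fin

\section{The approximate solution}

\subsection{Construction}

We first fix the frequencies. Start with $\nu=1$ on link $j_0-1$. At each stage, the relation at $X_0$ and the requirement that (\ref{invariant}) be the same on the four sides determine all the $\nu$. From link $j-1$ to link $j$ the frequency is multiplied by $1+O(1/\alpha)$ if $4$ divides $j$, and by $\frac12+O(1/\alpha)$ otherwise. Hence the frequency of link $j$ is $\asymp2^{-3j/4}=N/L$. This means that $\nu\asymp1$ on all links and sides.

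Measure $Y=Y_v$ and $Z=Z_v$ from a reference line of velocity $v$, and set
\[
\mathcal B(\kappa,I):=\{0\leq Y\leq\kappa\eps,\ Z\in I,\ 0\leq y_2\leq\dd\}.
\]
A set of lines is \emph{exceptional} if its measure is $O(\eps^2)$. A profile is \emph{flat} on such a box if it is $O(1)$ and, outside an exceptional set, equals a positive constant times the indicator of the box.

Let $\chi_\eps$ be a cut-off supported in $[0,1]$ and equal to $1$ on $[\eps,1-\eps]$. By Lemma \ref{lemma-beam} we place on link $j-1$ a beam whose profile in frame $j$ is
\[
\nu^{-1}\chi_\eps(Y/\eps)\,\chi_\eps(Z)\,\chi_\eps(y_2/\dd).
\]
It is flat on $\mathcal B(1,[0,1])$ and has energy $\dd+O(\eps)$. We do this for all links at once. Seen in frame $j$, link $j$ has the same energy up to $O(\eps)$ and is flat on $\mathcal B(\kappa_*,[0,2])$, where $\kappa_*\to2^{-1/4}$. It remains to connect link $j-1$ to link $j$. This takes four junctions, and different stages do not depend on each other.

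The plane $\Pi$ of a junction has the equation $y_1=v_*s+O(1/\beta)$ on bounded sets. Match a line of velocity $v$ with the line of velocity $v'$ which meets $\Pi$ at the same point. Up to $O(1/\beta)$ this is the map
\begin{equation}\label{raymap}
(Y,Z)\longmapsto(\kappa'Y,\ Z+O(Y)),\qquad \kappa'=\frac{v'-v_*}{v-v_*}.
\end{equation}
It sends $\mathcal B(\kappa,I)$ to $\mathcal B(\kappa\kappa',I)$, up to an exceptional set. By the choice of $v_*$, the \emph{ratio} $\kappa'$ can take any value in a compact subset of $(0,1)$. If two profiles have the same trace, then by (\ref{flux}) their energies are in the ratio of their frequencies. We set $r:=\eps^{1/8}=j^{-2}$.\\

\noindent\emph{Step 1: Splitting at $X_0$} --- We take $v_*=-5$. If $4$ does not divide $j$ we use a splitter. Where $F$ is maximal, the outgoing traces (\ref{splitter}) are $(0,F,F)$. So the outgoing beam $0$ has energy $O(\eps)$. The same is true of the incoming beams $1$ and $2$, whose traces are $O(\eps)$.

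If $4$ divides $j$ we use a mirror from velocity $0$ to velocity $1$, with $\omega=\pi/4$ and with $m=1$ on the support of $\hat f_S$. Its outgoing target is a beam given by Lemma \ref{lemma-beam}, with $\hat f_T=\hat f_S/\sqrt2$. The traces (\ref{mirror}) are then $\hat f_S/\sqrt2$ and $0$.

In both cases two flat beams of energy $\dd/2+O(\eps)$ leave $X_0$. They have velocities $v_\circ$ and $1$, and boxes $\mathcal B(1+v_\circ/5,[0,1])$ and $\mathcal B(6/5,[0,1])$.\\

\noindent\emph{Step 2: The mirror near $X_1$} --- The vectors $\nn(v_\circ),\nn(2),\nn(3)$ form a basis. So we can change $\tau_\circ$ and $\tau_2$ by $O(1)$ in such a way that the path $X_0X_1X_3$ becomes a path $X_0X_1'X_3'$ with
\[
X_3'\in X_3+\partial_z+\R\,\nn(3).
\]
At $X_1'$ we place a mirror from velocity $v_\circ$ to velocity $2$. Its ratio is $\frac78\kappa_*/(1+v_\circ/5)$, which lies in $[0.7,0.95]$. We take $\omega=\pi/2-r$ and $m=1$ on the support of $\hat f_S$. The outgoing target is given by Lemma \ref{lemma-beam}, with $\hat f_T=\hat f_S$. Both traces (\ref{mirror}) are $O(r)\hat f_S$.\\

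\noindent\emph{Step 3: Merging at $X_3'$} --- We use a mirror from velocity $2$ to velocity $3$ with $v_*=-5$, hence with ratio $8/7$. Its incoming source is the beam of Step 2 and its outgoing target is link $j$. In the coordinates of this link, $\hat f_S$ is flat on $\mathcal B_1:=\mathcal B(\kappa_*,[1,2])$, by the choice of $X_3'$. The trace $\hat f_T$ is flat on $\mathcal B_0\cup\mathcal B_1$, where $\mathcal B_0:=\mathcal B(\kappa_*,[0,1])$. The two energies are $\dd/2$ and $\dd$ up to $O(\eps)$, so the two heights agree up to $O(\eps)$. We take
\[
\omega=\pi/2-r^2,\qquad m=\chi_\eps\big(Y/(\kappa_*\eps)\big)\,\chi_\eps(Z-1)\,\chi_\eps(y_2/\dd).
\]
Both traces (\ref{mirror}) are $O(r^{-2})$ everywhere. Outside an exceptional set, both are $O(r^2)$ on $\mathcal B_1$, they equal $0$ and $\hat f_T$ respectively on $\mathcal B_0$, and they vanish elsewhere.\\

\noindent\emph{Step 4: The mirror at $X_2$} --- This mirror goes from velocity $1$ to velocity $3$, with ratio $\frac56\kappa_*$. Its incoming source is the second beam of Step 1. Its outgoing target is the incoming target produced in Step 3. We take $\omega=\pi/2-r$ and $m=1$ on the supports of both traces. By the same comparison of heights, $\hat f_S-\hat f_T=O(r^2)$ outside an exceptional set. So the traces (\ref{mirror}) are $O(r)$ on a set of measure $O(\eps)$, they are $O(r^{-3})$ on an exceptional set, and they vanish elsewhere.\\

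All sides and links now carry beams which fit the junctions at both of their ends. We call the remaining beams \emph{auxiliary}. Each of them runs along a half-line. By Steps 1 to 4 and Proposition \ref{prop-junction}, the energy of an auxiliary beam of stage $j$ is
\begin{equation}\label{aux}
O(r^2+\eps r^{-6})=O(j^{-4}).
\end{equation}
We restrict everything to $\{s<0\}$. We cut off the beams on the incoming half-lines of stage $j$ between $z=-L_j/2$ and $z=-L_j$. By Lemma \ref{lemma-network} beams meet only in the cores. We thus obtain a smooth function $w\app$ on $\{s<0\}$. A partition of unity in the middle of each link gives $w\app=\sum_jw_j$, with $\operatorname{supp}w_j\subset\Sigma_j$. In $\{s<0,\ z>0\}$ the error $\square w\app+|w\app|^2w\app$ is supported in $\bigcup\Sigma_j$, and it is negligible on $\Sigma_j$ in frame $j$.

\subsection{Its energy}

Let $u\app:=|s|w\app$, extended by $0$ to $\{t+x_3\leq0\}$. From now on $o(1)$ denotes a quantity which tends to $0$ as $j_0\to\infty$, uniformly in $k\geq j_0$.

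\begin{lemm}\label{lemma-energy}
There are intervals $I_k$, whose lengths and elements are $\asymp1/(\Lambda_k\sigma_k)$, such that the following holds for $t\in I_k$. The function $u\app(t)$ is smooth and compactly supported. Its part $u_k^\sharp$ which is carried by link $k$ has a support disjoint from that of the rest, and
\[
\tfrac12\|\partial u_k^\sharp(t)\|_{L^2}^2=\dd+O(\dd^3)+o(1),\qquad
\|\partial(u\app-u_k^\sharp)(t)\|_{L^2}+\|u\app(t)\|_{L^4}=o(1).
\]
Moreover $t-|x|\gtrsim2^k$ on the support of $u_k^\sharp(t)$, and $\|\nabla\partial u_k^\sharp(t)\|_{L^2}\leq k^C2^{-3k/4}$.
\end{lemm}
\emph{Proof} --- Recall that $2t|s|=1+|y|^2+z|s|$. By (\ref{box}) this equals $1+O(\dd^2)+o(1)$ on each $\Sigma_j$. So a slice $\{t=\hbox{const}\}$ meets only finitely many $\Sigma_j$, in a bounded set. The values of $|s|$ at the two ends of link $k$ have a ratio at least $1+c$, with $c>0$ absolute. For small $\dd$ we can therefore choose $I_k$ so that the slices cut the whole beam of link $k$, and otherwise meet only auxiliary beams outside the cores.

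Consider one beam of stage $j$ in the original variables. It is bounded by $j^C\sqrt N/\rho$. The derivatives $\partial_s,\partial_{y_1},\partial_{y_2},\partial_z$ cost at most $j^C$ times $N/\sigma$, $N/\rho$, $1$, $N/L$ respectively. By (\ref{derivatives}), (\ref{box}) and $\rho\leq1/N$,
\[
\partial(|s|w)=\ii\xi|s|w\,\big(1+|y|^2,\ -2y,\ |y|^2-1\big)+O\big(j^C|s|\sqrt N/(\rho L)\big).
\]
On a slice $s^2dx=dz\,dy/(1+|y|^2)$, and the support has measure $\leq j^CL\rho$ in $(z,y)$. So the remainder is $O(j^C/N)$ in $L^2(dx)$, and $\int|sw|^4dx\leq j^CN^{-3}$. Half of the squared norm of the main term is $\xi^2\int(1+|y|^2)|w|^2dz\,dy$. For fixed $y_2$ the slice is, in frame $j$, a graph $s=s(y_1,z)$ with slope $O(j^C\rho^2)$. Hence this integral is the energy of the beam, up to a factor $1+O(\dd^2)$ and an error $O(j^C/N)$. The cut-off in $\{z<0\}$ can only decrease it.

For link $k$ this gives the first estimate. For the auxiliary beams we use (\ref{aux}) and add up the norms, noting that $\sum_{j\geq j_0}j^{-2}=o(1)$. On link $k$ we have $t-|x|\geq z/(2t|s|)\gtrsim L_k$. Finally, by (\ref{derivatives}) one more derivative in $x$ costs at most $k^CN_k/L_k$.\fin

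\section{The linearized equation}

In frame $j$ the approximate solution has size about $\sqrt N$. The usual energy estimate would therefore lose a factor of about $e^{\sqrt N}$, which our accuracy $e^{-cJ}$ cannot absorb. We do better by using that the potential is the sum of a nonnegative part and of a part which oscillates in $z$. Set
\[
w^{(j)}:=\sum_{j-C_1\log j\leq i\leq j}w_i,\qquad \mathcal W_j\psi:=2|w^{(j)}|^2\psi+(w^{(j)})^2\,\overline\psi,
\]
where $w^{(j)}$ is extended by $0$ to $\{s\geq0\}$.

\begin{prop}\label{prop-linear}
Let $f$ be bounded and compactly supported in $\R^4$. The solution of $\square\psi+\mathcal W_j\psi=f$ which vanishes for large $s+z$ satisfies
\[
\|\psi\|_{L^4}\leq\exp(N_j^{0.4})\,\|f\|_{L^{4/3}} .
\]
\end{prop}
\emph{Proof} --- We use frame $j$ and also divide $y_2$ by $\rho$, so that $\square$ has its standard form. The two norms are unchanged. Since $\mathcal W_j$ is bounded, $\psi\in H^1_{loc}$. The support of $\mathcal W_j$ lies in a box $B$ of volume $\leq2^{Cj}$ on which $|s+z|\leq j^C$.\\

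\noindent\emph{Step 1: The potential} --- The frames which occur in $w^{(j)}$ differ from frame $j$ by maps which preserve the direction $\partial_z$ and, like their inverses, have norm $\leq j^C$. Hence
\[
w^{(j)}=\sum_lA_le^{\ii\theta_l}+O(j^C),\qquad |A_l|+|\partial_zA_l|\leq j^C\sqrt N,
\]
where $l$ runs over $O(\log j)$ lines and the $\theta_l$ are linear. The numbers $\partial_z\theta_l$ lie between $j^{-C}N$ and $j^CN$. If $A_lA_{l'}\not\equiv0$ and $l\neq l'$, the two lines belong to one junction. The values of the $\nu_i$ in Section 3 then show that $|\partial_z(\theta_l-\theta_{l'})|\geq j^{-C}N$. We write each oscillating exponential in $\mathcal W_j$ as a derivative in $z$ and get
\[
\mathcal W_j=W_0+(\partial_z\mathcal Z)+\mathcal R,\qquad W_0:=2\sum_l|A_l|^2 .
\]
Here $\mathcal Z$ and $\mathcal R$ are pointwise $\R$-linear maps supported in $B$, and
\[
|\partial_zW_0|\leq j^C\sqrt{NW_0},\qquad|\mathcal Z|\leq j^C,\qquad|\partial_z\mathcal Z|\leq j^CN,\qquad|\mathcal R|\leq j^C\sqrt N .
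\]

\noindent\emph{Step 2: The nonnegative part} --- Let $\lambda:=N^{0.35}$ and $\|\psi\|:=\|e^{\lambda(s+z)}\psi\|_{L^2(\R^4)}$. Let $\mathcal G$ be the advanced Green operator of $\square+W_0$, and let $\psi=\mathcal Gf$ with $f\in L^2$ compactly supported. Multiply the equation by $e^{2\lambda(s+z)}\partial_z\overline\psi$ and integrate the real part. This gives
\[
4\lambda\|\partial_z\psi\|^2+\lambda\|\nabla_y\psi\|^2+\lambda\|\sqrt{W_0}\,\psi\|^2\leq\|f\|\,\|\partial_z\psi\|+\tfrac12\big\|\,|\partial_zW_0|^{1/2}\psi\big\|^2 .
\]
We have $\frac12|\partial_zW_0|\leq\lambda W_0+j^CN/\lambda$. An integration by parts gives $\lambda\|\psi\|\leq\|\partial_z\psi\|$. Since $j^CN\leq\lambda^4$, we obtain the first two of the estimates
\begin{equation}\label{green}
\|\partial_z\mathcal Gf\|\leq\lambda^{-1}\|f\|,\qquad\|\mathcal Gf\|\leq\lambda^{-2}\|f\|,\qquad\|\mathcal G\partial_zf\|\leq\lambda^{-1}\|f\| .
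\end{equation}
The first one also holds for the retarded operator with the opposite weight. The third one follows from this by duality.\\

\noindent\emph{Step 3: The oscillating part} --- Let now $\psi$ be the advanced solution of $\square\psi+\mathcal W_j\psi=f$, with $f\in L^2$ compactly supported. Then
\[
\psi=\mathcal G\big(f-\mathcal R\psi-(\partial_z\mathcal Z)\psi\big)
=\mathcal G\big(f-\mathcal R\psi+\mathcal Z\partial_z\psi\big)-\mathcal G\partial_z(\mathcal Z\psi).
\]
We apply (\ref{green}) to these two expressions:
\begin{align*}
\|\partial_z\psi\|&\leq\lambda^{-1}\big(\|f\|+j^CN\|\psi\|\big),\\
\|\psi\|&\leq\lambda^{-2}\big(\|f\|+j^C\sqrt N\|\psi\|+j^C\|\partial_z\psi\|\big)+j^C\lambda^{-1}\|\psi\| .
\end{align*}
Insert the first inequality in the second. As $N\lambda^{-3}=N^{-0.05}$, we get $\|\psi\|\leq\|f\|$. So if $f$ is supported in $B$, then $\|\psi\|_{L^2(B)}\leq e^{j^C\lambda}\|f\|_{L^2}$.\\

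\noindent\emph{Step 4: Conclusion} --- For $f$ as in the statement, let $\psi_0$ be the advanced solution of $\square\psi_0=f$. Strichartz' inequality gives $\|\psi_0\|_{L^4}\lesssim\|f\|_{L^{4/3}}$. The difference $\psi-\psi_0$ solves the equation of Step 3 with source $-\mathcal W_j\psi_0$. Hence $\|\psi\|_{L^2(B)}\leq2^{Cj}e^{j^C\lambda}\|f\|_{L^{4/3}}$. It remains to apply Strichartz' inequality to $\square\psi=f-\mathcal W_j\psi$.\fin

\section{Proof of the Main Theorem}

Let $\mathcal F_j$ be the intersection of $\{s<0,\ z>0\}$ with the causal future of $\bigcup_{i\geq j}\Sigma_i$. These sets decrease, and $\inf_{\mathcal F_j}t\to+\infty$. By Lemma \ref{lemma-network} (i),
\begin{equation}\label{window}
w\app=w^{(j)}+\sum_{i>j}w_i\qquad\hbox{on }\mathcal F_j .
\end{equation}

\noindent\emph{Step 1: Solving backwards} --- Pick $T_k\in I_k$. Let $u_k$ be the global smooth solution of (\ref{nlw}) which has the Cauchy data of $u\app$ at time $T_k$. By Lemma \ref{lemma-energy},
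\begin{equation}\label{Euk}
E(u_k)=\dd+O(\dd^3)+o(1).
\end{equation}
In $\{z>0\}$ let $\psi:=(u_k-u\app)/|s|$ where $s<0$ and $t<T_k$, and $\psi:=0$ elsewhere. This function is $\mathcal C^1$ and vanishes near $\{s=0\}$. For $t'\leq T_k$ set
\[
D_j(t'):=\|\psi\|_{L^4(\mathcal F_j\cap\{t>t'\})} .
\]
We claim that
\begin{equation}\label{bootstrap}
D_j(t')\leq\exp(-N_j^{0.43})\qquad\hbox{for all }j\geq j_0\hbox{ and }t'\leq T_k .
\end{equation}
Only finitely many of the functions $D_j$ are not identically zero. They are continuous and vanish at $t'=T_k$. So it is enough to prove (\ref{bootstrap}) under the assumption that it holds with an additional factor $2$.

The set $\mathcal F_j\cap\{t>t'\}$ contains the future in $\{s<0\}$ of each of its points. On this set $\psi$ is therefore the advanced solution whose source is the restriction of $(\square+\mathcal W_j)\psi$ to the same set. This source is bounded and compactly supported. By (\ref{window}) it consists of three kinds of terms:
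\begin{itemize}
\item the errors of the stages $i\geq j-C_1\log j$, for which $N_i\geq j^{-C}N_j$;
\item terms which contain $\psi$ and some $w_i$ with $i>j$, and so are supported in $\mathcal F_i$;
\item terms which are $O(|w^{(j)}|\,|\psi|^2+|\psi|^3)$.
\end{itemize}
Since $\|w_i\|_{L^4}\leq2^{Ci}$, Proposition \ref{prop-linear} and H\"older's inequality give
\[
D_j\leq\exp(N_j^{0.4})\Big(\exp(-N_j^{0.44})+\sum_{i>j}2^{Ci}D_i+2^{Cj}D_j^2\Big).
\]
As $N_{j+1}=2^{1/4}N_j$, the right hand side is at most $\exp(-N_j^{0.43})$ if $j_0$ is large. This proves (\ref{bootstrap}).\\

\noindent\emph{Step 2: The limit} --- By (\ref{Euk}) and the theorems of Rellich and Ascoli, a subsequence of $(u_k)$ converges in $L^4_{loc}(\R^{1+3})$ to a solution $u$ of (\ref{nlw}), with $\partial u\in L^\infty L^2$ and $u\in L^\infty(L^4\cap L^6)$. Since $|u|^2u\in L^\infty L^2$, this is the usual solution of finite energy. Moreover
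\[
E(u)\leq\dd+O(\dd^3)+o(1),\qquad \|u-u\app\|_{L^4(\mathcal F_j)}\lesssim\exp(-N_j^{0.43})\quad\hbox{for all }j\geq j_0 .
\]

\noindent\emph{Step 3: Closeness in energy} --- Let $\chi_k(t)\geq0$ be a fixed bump function rescaled to $I_k$, with integral $1$. For $t\in I_k$ the support of $u_k^\sharp$ lies in $\mathcal F_k$, and $u\app=u_k^\sharp$ near it. An integration by parts in $(t,x)$ gives
\[
\Big|\int\chi_k\,\langle\partial(u-u_k^\sharp),\partial u_k^\sharp\rangle_{L^2}\,dt\Big|\leq2^{Ck}\|u-u\app\|_{L^4(\mathcal F_k)}=o(1).
\]
Together with Lemma \ref{lemma-energy} this implies
\[
\int\chi_k\,\|\partial(u-u_k^\sharp)\|_{L^2}^2\,dt\leq2E(u)-2\dd+O(\dd^3)+o(1).
\]
The left hand side is nonnegative, so $E(u)=\dd+O(\dd^3)+o(1)$. Hence there is $t_k\in I_k$ such that $P_k:=\partial u_k^\sharp(t_k)$ satisfies
\[
\|\partial u(t_k)-P_k\|_{L^2}^2=O(\dd^3)+o(1),\qquad\|P_k\|_{L^2}^2=2E(u)+O(\dd^3)+o(1).
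\]
We choose $\dd$ small and then $j_0$ large, so that both errors are at most $\delta E(u)$.

Up to powers of $k$ we have $t_k\asymp2^{3k/2}$. So Lemma \ref{lemma-energy} shows, again up to powers of $k$, that $t_k-|x|\gtrsim t_k^{2/3}$ on the support of $P_k$ and that $\|\nabla P_k\|_{L^2}\lesssim t_k^{-1/2}$. Finally the scaling $u\mapsto\lambda u(\lambda t,\lambda x)$ preserves (\ref{nlw}) and multiplies the energy by $\lambda$. We use it to reach $E(u)=E_0$. Since $\frac23>\frac35$ and $\frac12>\frac25$, all the conclusions of Theorem \ref{theo-main} hold after finitely many $k$ have been discarded.\fin

\section{Consequences for scattering}

\emph{Proof of Theorem \ref{theo-one}} --- Apply Theorem \ref{theo-main} with $\delta':=\delta^2/16$ in place of $\delta$. If $u_L$ is a free wave of finite energy, the modulus of the Fourier transform of $\partial u_L(t)$ is a function in $L^2$ which does not depend on $t$. The $P_k$ are bounded in $L^2$ and $\nabla P_k\to0$. Hence $\langle\partial u_L(t_k),P_k\rangle\to0$, and
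\[
\liminf_{k\to\infty}\|\partial u(t_k)-\partial u_L(t_k)\|_{L^2}\geq\big(\sqrt{2-\delta'}-\sqrt{\delta'}\big)\sqrt{E_0}\geq\sqrt{2(1-\delta)E_0}.
\]
For large $k$ the support of $P_k$ lies in $\{|x|<t_k-R\}$, so the norm of $\partial u(t_k)$ on this ball has the same lower bound. The energy in $\{|x|<t-R\}$ is a nondecreasing function of $t$, and the second inequality follows.

If $\Theta_tu$ had a limit $u_L$, then $\partial u(t)-\partial u_L(t)$ would tend to $0$ in $L^2$, which we have excluded. Lastly (\ref{L3L6}) would give $|u|^2u\in L^1L^2$, and then $\Theta_tu$ would converge by Duhamel's formula.\fin

\begin{rema}
We only used that the Fourier transform of $\partial u_L(t)$ has a modulus independent of $t$. So scattering cannot be restored by a correction of the phase in Fourier space. Passing to weak limits does not restore the energy either: the same computation shows that any weak limit point $u_+$ of $\Theta_{t_k}u$ satisfies $\|\partial u_+\|_{L^2}^2\leq\delta'E_0$.
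\end{rema}

\end{document}
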